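\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newenvironment{proof}{{\bf Proof}:}{\vskip 5mm}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{cor}[proposition]{Corollary}
\newtheorem{example}[proposition]{Example}

\newcommand{\zz}{{\bf Z}}
\newcommand{\qq}{{\bf Q}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\cov}[1]{\langle #1\rangle}

\begin{document}

\begin{center}
{\Large\bf Which localizations preserve nilpotent spaces}\\
\vspace{3mm}
{Claude. Autonomous unpublished manuscript}
\end{center}
\tableofcontents
\parskip=0.1in

\section{Introduction}

The phenomenon studied in this paper is already visible in one example:

{\em There is a space whose fundamental group is $\zz$ and acts trivially on all higher homotopy groups, but whose nullification with respect to $B\zz/2$ is not nilpotent.}

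A connected space is nilpotent if its fundamental group is nilpotent and acts nilpotently on each higher homotopy group. Localization at a set of primes and $p$-completion take nilpotent spaces to nilpotent spaces \cite{BK}. Dror Farjoun asked whether the localization $L_f$ with respect to an arbitrary map $f$ does the same; see \cite{DF} and the survey \cite{Cas}. We consider the sharper problem of deciding which localizations have this property. We solve it for the two standard families, the nullifications $P_A$ and the homological localizations $L_E$, and also for localizations with respect to maps of simply connected spaces.

The closest positive results known to me concern Postnikov stages and principal fibrations. Their behavior under localization was studied by Dror Farjoun and Smith \cite{FS}, Bousfield \cite{B97}, and Dwyer and Farjoun \cite{DwF}. Chach\'olski, Farjoun, Flores and Scherer \cite{CFFS} proved that cellular approximations of nilpotent Postnikov stages are again nilpotent Postnikov stages. For spaces with infinitely many homotopy groups there is a new difficulty. As Neisendorfer \cite{N} discovered, a localization may reconstruct the low dimensional homotopy groups of a space from an arbitrarily highly connected cover. We show that for the families above this is the only obstruction.

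Let $f$ be a map of connected spaces. Call a prime $p$ {\em exceptional} for $f$ if $f$ is not a mod $p$ homology equivalence and $L_f$ takes no mod $p$ Moore space to a point. Theorem \ref{negative} asserts that for any $f$ with an exceptional prime there is a nilpotent space $X$ with $\pi_1X=\zz$ such that $L_fX$ is not nilpotent. Theorem \ref{main} gives the converse for nullifications and for maps of simply connected spaces. Thus $P_A$ preserves nilpotent spaces if and only if for every prime $p$ one has
$$\tilde H_*(A;\zz/p)=0\qquad\mbox{or}\qquad P_AM(\zz/p,m)\simeq *\ \mbox{ for some }m.$$
For a finite complex $A$ this condition can be read off from mod $p$ homology and mod $p$ $K$-theory (Corollary \ref{finite}).

Theorem \ref{homological} says that $L_E$ preserves nilpotent spaces if and only if it coincides on connected spaces with the localization for an ordinary homology theory. In particular nilpotence is not preserved by the localizations with respect to complex $K$-theory or to the Morava $K$-theories $K(n)$, $1\le n<\infty$.

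Two questions are not settled here. For a general map $f$ we prove only that the absence of exceptional primes is necessary. Also, the nilpotent spaces which we construct are infinite complexes, and we prove no negative result about localizations of finite ones.

There are two technical tools. The positive results rest on Proposition \ref{key}, which gives conditions under which the contractibility of $\Map_*(C,Y)$ forces $\Hom(H_nC,\pi_nY)=0$. Its proof uses Eilenberg--Mac Lane spaces as test objects, a method due to Bousfield \cite{B82,B94}. The negative results combine Neisendorfer's use of connected covers with Propositions \ref{detect} and \ref{long}, which produce local spaces with arbitrarily long unipotent monodromy in a fixed degree.

\section{Elementary properties of null spaces}
\subsection{Localizations and killed spaces}

Spaces are simplicial sets, replaced by Kan complexes when necessary. Spaces and maps are pointed unless the context says otherwise. We write $X\cov{k}$ for the $k$-connected cover of $X$, taken to be the Eilenberg subcomplex so that it is functorial, and $P_kX$ for the $k$-th Postnikov section. The Moore space $M(H,j)$ has reduced homology $H$ in degree $j$. The mapping torus of a self-equivalence $\sigma$ of $X$ is denoted by $X_\sigma$. If $X$ is simply connected then $\pi_1X_\sigma=\zz$, and a generator acts on $\pi_nX_\sigma=\pi_nX$, $n\ge2$, by $\sigma$.

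Through the whole paper $f$ is a map between connected spaces. A space $Y$ is $f$-local if $\Map_*(f,Y)$ is a weak equivalence. This depends only on the component of the base point, and $\Map_*(W,Y)$ is then $f$-local for every $W$. A map $g$ of connected spaces is an $f$-equivalence if $\Map_*(g,Y)$ is a weak equivalence for all $f$-local $Y$. Every connected $X$ has a functorial $f$-equivalence $X\to L_fX$ to a connected $f$-local space. For $f:A\to *$ local spaces are called $A$-null and $L_f$ is written $P_A$.

\begin{definition}
A connected space $B$ is killed by $L_f$ if every $f$-local space is $B$-null, or equivalently if $L_fB\simeq *$. It is killed by $A$ if it is killed by $P_A$.
\end{definition}

The cofiber of an $f$-equivalence is killed by $L_f$. If $L_f$ kills $A$ and $A$ kills $B$ then $L_f$ kills $B$. We will use the following standard results.
\begin{enumerate}
\item[(L1)] The functor $L_f$ can be defined on unpointed spaces, it preserves finite products up to weak equivalence, and a homotopy colimit of $f$-equivalences is an $f$-equivalence \cite[Ch.~1]{DF}.
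\item[(L2)] A fibration of connected spaces whose fiber is killed by $L_f$ is an $f$-equivalence. The homotopy fiber of $X\to P_AX$ is killed by $A$ (\cite[1.H]{DF}, \cite[\S4]{B94}).
\item[(L3)] For a simply connected $X$ the map $\Omega X\to\Omega L_{\Sigma f}X$ is an $f$-localization (\cite[3.A]{DF}, \cite[\S3]{B94}).
\item[(L4)] A connected space $C$ kills its infinite symmetric product $SP^\infty C$ \cite[4.A]{DF}.
\end{enumerate}
It follows that the class of spaces killed by $L_f$ is closed under retracts, pointed homotopy colimits, smash products with arbitrary spaces, and extensions by fibrations.

\begin{lemma}\label{EM}
Let $C$ be a connected space and $i\ge1$. Then one has:
\begin{enumerate}
\item $C$ kills $K(H_iC,j)$ for all $j\ge i$,
\item if $H_i(C;\zz/p)\ne0$ then $C$ kills $K(B,j)$ for all $p$-torsion abelian groups $B$ and all $j\ge i+1$,
\item if $H_i(C;\qq)\ne0$ then $C$ kills $K(\qq,j)$ for all $j\ge i+1$.
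\end{enumerate}
\end{lemma}
\begin{proof}
By the Dold--Thom theorem $K(H_iC,j)$ is a retract of $SP^\infty\Sigma^{j-i}C$, so the first assertion follows from (L4). For $k=\zz/p$ or $k=\qq$ the group $H_{i+1}(C\wedge M(k,1))=H_i(C;k)$ is a vector space over $k$. If it is not zero, the first assertion shows that $C$ kills $K(k,j)$ for $j\ge i+1$. One passes from $\zz/p$ to finite abelian $p$-groups by extensions, and to all $p$-torsion abelian groups by filtered colimits.
\end{proof}

\begin{definition}\label{exc}
A prime $p$ is exceptional for $f$ if $f$ is not a mod $p$ homology equivalence and $L_f$ kills none of the spaces $M(\zz/p,m)$, $m\ge2$.
\end{definition}

\begin{lemma}\label{covers}
Suppose that $f$ is not a mod $p$ homology equivalence. Then there is $n\ge2$ with the following property. If $\pi_tQ$ is $p$-torsion for all $t\ge n$, then $Q\cov{k}\to Q\cov{n-1}$ is an $f$-equivalence for all $k\ge n-1$.
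\end{lemma}
\begin{proof}
Apply Lemma \ref{EM}(2) to the cofiber of $f$. It gives $n\ge2$ such that $L_f$ kills $K(B,j)$ for all $p$-torsion $B$ and all $j\ge n-1$. The fiber of $Q\cov{t}\to Q\cov{t-1}$ is $K(\pi_tQ,t-1)$, so the lemma follows from (L2).
\end{proof}

\subsection{Homotopy groups of null spaces}

For abelian groups $H$ and $B$ write $H\perp B$ if $\Hom(H,B)=\Ext(H,B)=0$. Thus $\zz/p\perp B$ means that $B$ is uniquely $p$-divisible. For $t\ge2$ there is the universal coefficient sequence
$$0\to\Ext(H,\pi_{t+1}Y)\to[M(H,t),Y]\to\Hom(H,\pi_tY)\to0.$$
It shows that for $j\ge2$
\begin{equation}\label{moore}
\mbox{if $Y$ is $M(H,j)$-null then $H\perp\pi_tY$ for all $t>j$.}
\end{equation}
For Eilenberg--Mac Lane spaces the corresponding statement needs a hypothesis in high degrees.

\begin{lemma}\label{descend}
Let $Y$ be simply connected, $H$ an abelian group and $k\ge2$. Suppose that $Y$ is $K(H,j)$-null for all $j\ge k$ and that $H\perp\pi_tY$ for all sufficiently large $t$. Then $H\perp\pi_tY$ for all $t>k$, and $\Hom(H,\pi_kY)=0$.
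\end{lemma}
\begin{proof}
If $H\perp B$ then every $K(B,s)$ is $M(H,j)$-null for $j\ge2$. By Lemma \ref{EM}(1) it is also $K(H,j)$-null.

Let $t\ge k$ and assume that $H\perp\pi_sY$ for all $s>t$. Apply $\Map_*(K(H,j),-)$ to the fiber sequences
$$P_sY\to P_{s-1}Y\to K(\pi_sY,s+1),\qquad s>t,$$
and pass to the limit. We find that $\Map_*(K(H,j),Y)\to\Map_*(K(H,j),P_tY)$ is a weak equivalence. Hence $P_tY$ is $K(H,j)$-null for all $j\ge k$.

Now let $j\in\{t-1,t\}$ with $j\ge k$, and consider the exact sequence of pointed sets
$$[K(H,j),\Omega P_{t-1}Y]\to H^t(K(H,j);\pi_tY)\to[K(H,j),P_tY].$$
The last term is trivial by the previous paragraph. The first is trivial because $K(H,j)$ is $(t-2)$-connected and $\Omega P_{t-1}Y$ has no homotopy above degree $t-2$. So the middle term is zero. For $j=t$ this says that $\Hom(H,\pi_tY)=0$. If $t>k$ we may also take $j=t-1$, and then the middle term contains $\Ext(H,\pi_tY)$. The lemma follows by descending induction on $t$.
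\end{proof}

\begin{proposition}\label{key}
Let $C$ be connected and let $Y$ be simply connected and $C$-null. Suppose that for each prime $p$ with $\tilde H_*(C;\zz/p)\ne0$ the group $\pi_tY$ is uniquely $p$-divisible for all sufficiently large $t$. Then
$$\Hom(H_nC,\pi_nY)=0\qquad\mbox{for all }n\ge2.$$
\end{proposition}
\begin{proof}
Put $G=H_nC$. By Lemma \ref{EM}(1), $Y$ is $K(G,j)$-null for $j\ge n$. In view of Lemma \ref{descend} it is enough to show that $G\perp\pi_tY$ for large $t$.

Let $S$ be the set of primes $p$ for which $G$ is not uniquely $p$-divisible. For $p\in S$ one of the groups $H_n(C;\zz/p)$, $H_{n+1}(C;\zz/p)$ is not zero, so $Y$ is $K(\zz/p,j)$-null for $j\ge n+2$. By our hypothesis and Lemma \ref{descend}, $\pi_tY$ is uniquely $p$-divisible for $t>n+2$. This bound does not depend on $p$. Therefore, for $t>n+2$, the group $\pi_tY$ is a $\zz[S^{-1}]$-module and $T\perp\pi_tY$ for every $S$-torsion group $T$.

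If $G\otimes\qq\ne0$ then $Y$ is $K(\qq,j)$-null for large $j$ by Lemma \ref{EM}(3). For odd $j$ we have $K(\qq,j)\simeq M(\qq,j)$, so $\qq\perp\pi_tY$ for large $t$ by (\ref{moore}). In all cases $G\otimes\qq\perp\pi_tY$ for large $t$.

The kernel and the cokernel of $G\to G\otimes\qq$ are $S$-torsion groups. If two terms of a short exact sequence satisfy the relation $-\perp\pi_tY$ then so does the third. Applying this twice we get $G\perp\pi_tY$ for large $t$.
\end{proof}

\section{Local spaces with unipotent monodromy}
\subsection{Detection of monodromy}

The mapping torus of a self-equivalence of a local space need not be local, and even the circle need not be. In this subsection we describe mapping tori which can at least be mapped to local spaces injectively on higher homotopy groups.

Let $G$ be a connected simplicial group, $U$ a connected finite complex, $u:U\to G$ a pointed map and $Z$ an $f$-local Kan complex. The group $G$ acts by right translations on the space $\Map(G,Z)$ of unpointed maps, fixing the constant map at the base point. Put
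$$N=\Map(G,Z)\cov{1},\qquad Q=\Map_*(U,N)\cov{1},$$
and let $\sigma$ be the automorphism of $Q$ given by $(\sigma q)(x)=u(x)\cdot q(x)$. For $t\ge2$ we have
\begin{equation}\label{groups}
\pi_tQ=[\Sigma^t(U\wedge G_+),Z],
\end{equation}
and $\sigma$ acts on this group by composition with $(x,g)\mapsto(x,g\,u(x))$.

\begin{lemma}\label{unipotent}
For $t\ge2$ one has $(\sigma-1)^{\dim U}=0$ on $\pi_tQ$.
\end{lemma}
\begin{proof}
We may pass to realizations and replace $U$ by a CW complex of at most the same dimension with one vertex. Filter $\pi_t\Map_*(U,N)$ by the kernels $F^k$ of the restrictions to the skeleta $U_k$. Then $F^0$ is the whole group, $F^{\dim U}=0$, and $F^{k-1}/F^k$ is a $\sigma$-equivariant subquotient of $\pi_t\Map_*(U_k/U_{k-1},N)$. The last group is a product over the $k$-cells. On the factor which corresponds to a cell, $\sigma$ is induced by pointwise multiplication with the composite $D^k\to U\to G$. This composite is freely homotopic to the constant map $1$ since $G$ is connected. As $G$ fixes the base point of $N$, such a homotopy shows that $\sigma$ acts as the identity on the factor. Hence $(\sigma-1)F^{k-1}\subset F^k$.
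\end{proof}

\begin{proposition}\label{detect}
There are an $f$-local space $Y$ and a map $Q_\sigma\to Y$ which is injective on $\pi_t$ for all $t\ge2$.
\end{proposition}
\begin{proof}
Let $W=N_{hG}$ be the Borel construction. It is simply connected, and the fixed base point of $N$ gives a section of the fibration
$$N\to W\to BG.$$
Therefore $\Omega W\simeq\Omega N\times G$, and $\Omega N\to\Omega W$ has a homotopy retraction. Put $W'=L_{\Sigma f}W$. The space $\Omega N$ is $f$-local, being equivalent to the base component of $\Omega\Map(G,Z)$. By (L3) the retraction extends over $\Omega W'$. So $\Omega N\to\Omega W'$ has a homotopy retraction too.

Put $Y=\Map_*(U,W')$. The map $\Map_*(f,W')$ becomes a weak equivalence after looping, because $W'$ is $\Sigma f$-local. It is therefore a weak equivalence on base components. Since $U$ is connected,
$$\Map_*(f,Y)=\Map_*(U,\Map_*(f,W'))$$
is a weak equivalence, that is, $Y$ is $f$-local.

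Consider the fibration with a section
$$\Map_*(U,N)\to\Map_*(U,W)\to\Map_*(U,BG).$$
Over the base component it is the Borel construction for the pointwise action of the group $\Map_*(U,G)\simeq\Omega\Map_*(U,BG)$. Its pull-back along the loop defined by $u$ is thus the mapping torus of the multiplication by $u$. We obtain maps
$$Q_\sigma\to\Map_*(U,W)\to Y.$$
On $\pi_t$, $t\ge2$, the composite is the homomorphism induced on $\pi_{t-1}$ by
$$\Map_*(U,\Omega N)\to\Map_*(U,\Omega W'),$$
and this map has a homotopy retraction.
\end{proof}

\subsection{Long monodromy in a fixed degree}

\begin{proposition}\label{long}
Suppose that $L_f$ kills none of the spaces $M(\zz/p,m)$, $m\ge2$. Then for all $n\ge2$ and $j\ge1$ one can choose $G,U,u,Z$ so that the groups $\pi_tQ$ are $p$-torsion and $(\sigma-1)^j\ne0$ on $\pi_nQ$.
\end{proposition}
\begin{proof}
Put $d=n+2j+1$ and
$$Z=\Map_*\bigl(M(\zz/p,2),\,L_fM(\zz/p,d+2)\bigr).$$
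This space is $f$-local. The groups (\ref{groups}) are homotopy groups with coefficients in $\zz/p$ of a mapping space, so they are annihilated by $p^2$. The localization map of $M(\zz/p,d+2)$ is not null-homotopic, since otherwise the identity of its target would be null-homotopic. Its adjoint is a non-zero element $\gamma\in\pi_dZ$.

Let $G$ be the Kan loop group of a wedge of $j$ copies of $S^3$, and let $e_1,\dots,e_j:S^2\to G$ be adjoint to the inclusions of the summands. The ring $H_*G$ is the tensor algebra on the corresponding classes $x_1,\dots,x_j$ of degree $2$, and $\Sigma G$ is equivalent to a wedge of spheres \cite{J55}. Hence there is a map
$$a:S^1\wedge G\to S^{2j+1}$$
which induces on homology the functional ``coefficient of the word $x_1x_2\cdots x_j$''. Put $U=S^1\times(S^2)^j$ and
$$u(\theta,s_1,\dots,s_j)=e_j(s_j)\cdots e_2(s_2)e_1(s_1).$$

For $r\ge0$ consider the map
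$$a_r:U\to S^{2j+1},\qquad a_r(\theta,s)=a\bigl(\theta\wedge u(\theta,s)^r\bigr).$$
The pointwise power $u^r$ takes the fundamental class of $(S^2)^j$ to the part of
$$\bigl((1+x_j)\cdots(1+x_2)(1+x_1)\bigr)^r$$
which has degree one in each letter. In each of the $r$ factors the letters appear in decreasing order. To obtain the word $x_1\cdots x_j$ one must therefore choose $j$ different factors and take one letter from each. So $a_r$ has degree $\binom rj$. Let $c:U\to S^{2j+1}$ be the collapse onto the top cell. By Hopf's theorem
$$\Sigma^na_r=\binom rj\,\Sigma^nc\qquad\mbox{in }[\Sigma^nU,S^d].$$

Let $\alpha\in\pi_nQ$ be the class of the composite
$$\Sigma^n(U\wedge G_+)\longrightarrow\Sigma^n(S^1\wedge G)\xrightarrow{\ \Sigma^na\ }S^d\xrightarrow{\ \gamma\ }Z,$$
where the first map comes from the projections $U\to S^1$ and $G_+\to G$. Restriction to $U\wedge\{1\}_+$ is a homomorphism $\pi_nQ\to[\Sigma^nU,Z]$, and it takes $\sigma^r\alpha$ to $\gamma\circ\Sigma^na_r$. Composition with $\gamma$ is additive for the group structures defined by the suspension coordinates. Hence $(\sigma-1)^j\alpha$ restricts to
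$$\sum_{r=0}^j(-1)^{j-r}\binom jr\binom rj\,(\gamma\circ\Sigma^nc)=\gamma\circ\Sigma^nc.$$
Since $U$ is a product of spheres, $\Sigma^nc$ has a homotopy section. Therefore $\gamma\circ\Sigma^nc\ne0$.
\end{proof}

\section{Nilpotence results}

\begin{theorem}\label{negative}
Let $f$ be any map of connected spaces which has an exceptional prime. Then there is a nilpotent space $X$ with $\pi_1X=\zz$ such that $L_fX$ is not nilpotent.
\end{theorem}
\begin{proof}
Let $p$ be exceptional and let $n$ be given by Lemma \ref{covers}. For each $j\ge1$ take $(Q_j,\sigma_j)$ as in Proposition \ref{long}, an element $\alpha_j\in\pi_nQ_j$ with $(\sigma_j-1)^j\alpha_j\ne0$, and a map $h_j:(Q_j)_{\sigma_j}\to Y_j$ as in Proposition \ref{detect}. Let $X$ be the mapping torus of $\prod_j\sigma_j$ on
$$\prod_{j\ge1}Q_j\cov{n+j}.$$
For $t\ge2$ the group $\pi_tX$ is the product of the finitely many groups $\pi_tQ_j$ with $j<t-n$. By Lemma \ref{unipotent} the space $X$ is nilpotent.

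Fix $j$. The projection to the $j$-th factor defines a map $X\to(Q_j)_{\sigma_j}$. Its composite with $h_j$ extends to a map $\rho_j:L_fX\to Y_j$ because $Y_j$ is local. The inclusion of the $j$-th factor defines a map $Q_j\cov{n+j}\to X\to L_fX$. By Lemma \ref{covers} it extends up to homotopy to a map
$$\iota_j:Q_j\cov{n-1}\to L_fX.$$
The map $\rho_j\iota_j$ and the restriction of $h_j$ to $Q_j\cov{n-1}$ are homotopic on $Q_j\cov{n+j}$. By the same lemma they are homotopic.

Let $\beta_j=(\iota_j)_*\alpha_j\in\pi_nL_fX$, and let $\tau\in\pi_1L_fX$ be the image of the generator of $\pi_1X$. Then $(\rho_j)_*\beta_j=(h_j)_*\alpha_j$, and $(\rho_j)_*\tau$ is the image under $h_j$ of the generator of $\pi_1(Q_j)_{\sigma_j}$. Therefore
$$(\rho_j)_*\bigl((\tau-1)^j\beta_j\bigr)=(h_j)_*\bigl((\sigma_j-1)^j\alpha_j\bigr)\ne0.$$
This holds for all $j$ with the same $n$ and $\tau$, so $\pi_1L_fX$ does not act nilpotently on $\pi_nL_fX$.
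\end{proof}

For the converse we need control over the fundamental group. Call $f$ {\em admissible} if it is either of the form $A\to *$ or a map between simply connected spaces.

\begin{lemma}\label{universal}
Let $f$ be admissible, $X$ connected and $Y=L_fX$. Let $\tilde Y$ be the universal cover of $Y$ and $\bar X=X\times_Y\tilde Y$. Then one has:
\begin{enumerate}
\item $\tilde Y$ is $f$-local,
\item $\pi_1X\to\pi_1Y$ is surjective, so that $\bar X$ is connected,
\item $\bar X\to\tilde Y$ is an $f$-equivalence.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $Y'\to Y$ be a connected covering. For a connected $W$, the space $\Map_*(W,Y')$ is the union of those components of $\Map_*(W,Y)$ whose elements take $\pi_1W$ into $\pi_1Y'$. These are all the components if $W$ is simply connected, and also if $\Map_*(W,Y)$ is contractible. So $Y'$ is $f$-local, which proves the first assertion.

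Take for $Y'$ the covering which corresponds to the image of $\pi_1X$. The lifting $X\to Y'$ extends to $Y$ and gives a homotopy section of $Y'\to Y$. This proves the second assertion.

The maps $\bar X\to\tilde Y$ and $X\to Y$ have the same homotopy fiber. For $f:A\to *$ the third assertion therefore follows from (L2). Let $f$ be a map of simply connected spaces. Then the first paragraph shows that a connected space is local if and only if its universal cover is. Put $\Gamma=\pi_1X$. The space $L_f\tilde X$ is simply connected by the second assertion, so it is the universal cover of $(L_f\tilde X)_{h\Gamma}$, and the latter space is local. By (L1) the map $X\simeq\tilde X_{h\Gamma}\to(L_f\tilde X)_{h\Gamma}$ is an $f$-equivalence. It is thus the localization of $X$, and $\bar X\to\tilde Y$ is the localization of $\tilde X$.
\end{proof}

For a group $\pi$ let $I$ be the augmentation ideal of $\zz[\pi]$. A $\pi$-module is nilpotent if it is annihilated by a power of $I$. Such modules are closed under submodules, quotients and extensions.

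\begin{lemma}\label{algebra}
Let $h:M\to G$ be a homomorphism of $\pi$-modules with nilpotent kernel and cokernel. If there are no non-zero homomorphisms of abelian groups $G\to M$, then $M$ is nilpotent.
\end{lemma}
\begin{proof}
Let $I^c$ annihilate the kernel and the cokernel, and let $r,s\in I^c$. For $g\in G$ choose $m$ with $h(m)=rg$. The element $sm$ does not depend on this choice and is additive in $g$. Hence it is always zero. Taking $g=h(m')$ and $m=rm'$ we get $srm'=0$. So $I^{2c}M=0$.
\end{proof}

\begin{theorem}\label{main}
Let $f$ be admissible. Then $L_f$ takes all nilpotent spaces to nilpotent spaces if and only if $f$ has no exceptional primes.
\end{theorem}
\begin{proof}
The ``only if'' part is Theorem \ref{negative}. Assume that there are no exceptional primes and let $X$ be nilpotent. We use the notation of Lemma \ref{universal}. The group $\pi=\pi_1Y$ is a quotient of $\pi_1X$, so it is nilpotent.

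Let $C$ be the homotopy cofiber of $\bar X\to\tilde Y$. By Lemma \ref{universal} the space $\tilde Y$ is $C$-null. Let $p$ be a prime. If $f$ is a mod $p$ homology equivalence then all the spaces $K(\zz/p,t)$ are $f$-local, and so $\tilde H_*(C;\zz/p)=0$. Otherwise $L_f$ kills a mod $p$ Moore space, and $\pi_tY$ is uniquely $p$-divisible for large $t$ by (\ref{moore}). Thus Proposition \ref{key} applies and gives
\begin{equation}\label{vanish}
\Hom\bigl(H_n(\tilde Y,\bar X),\pi_nY\bigr)=0\qquad(n\ge2).
\end{equation}

The deck group of a connected regular covering of a nilpotent space acts nilpotently on each homology group of the covering space. This is a special case of the fact that in a nilpotent fibration the fundamental group of the base acts nilpotently on the homology of the fiber \cite[II.5.4]{BK}. In particular the $\pi$-modules $H_i\bar X$ are nilpotent.

We prove by induction on $n\ge2$ that $\pi_nY$ is a nilpotent $\pi$-module. By the inductive assumption $P=P_{n-1}Y$ is a nilpotent space, so the $\pi$-modules $H_i\tilde P$ are nilpotent. The relative Hurewicz theorem for $\tilde Y\to\tilde P$ and the homology sequence of $(\tilde Y,\bar X)$ give exact sequences of $\pi$-modules
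$$H_{n+1}\tilde P\to\pi_nY\to H_n\tilde Y\to H_n\tilde P,$$
$$H_n\bar X\to H_n\tilde Y\to H_n(\tilde Y,\bar X)\to H_{n-1}\bar X.$$
The outer terms of both are nilpotent. Hence the composite $\pi_nY\to H_n(\tilde Y,\bar X)$ has nilpotent kernel and cokernel. By (\ref{vanish}) and Lemma \ref{algebra} the module $\pi_nY$ is nilpotent.
\end{proof}

For admissible maps the failure of nilpotence can always be seen on a space of finite type.

\begin{proposition}
If $f$ is admissible and $p$ is exceptional, then the space $X$ of Theorem \ref{negative} can be chosen so that all its higher homotopy groups are finite $p$-groups.
\end{proposition}
\begin{proof}
The circle is $f$-local. This is clear for a map of simply connected spaces. If $S^1$ were not $A$-null then $\pi_1A$ would map onto $\zz$ and $S^1$ would be a retract of $A$. Then $A$ would kill every connected space, and $p$ would not be exceptional. It follows that the mapping torus of a self-equivalence of a simply connected local space is local: for $A\to *$ both the base and the fiber are null, and for a map of simply connected spaces the universal cover is local.

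Let $n$ be as in Lemma \ref{covers} and $M=M(\zz/p,n)$. Its homotopy groups are finite $p$-groups. The space $L_fM$ is simply connected and not contractible, so $B=\pi_kL_fM\ne0$ for some $k\ge2$. Put
$$V=\prod_{j\ge1}\bigl(M\cov{n+j}\bigr)^{p^j},$$
let $\sigma$ permute the factors of each block cyclically, and let $X=V_\sigma$. Each $\pi_tV$ is a finite $p$-group on which $\sigma$ has $p$-power order. So $X$ is nilpotent.

By (L1) and the first paragraph, $L_fX\simeq(L_fV)_\sigma$. The $j$-th block is an equivariant retract of $V$, and its localization is $(L_fM)^{p^j}$ by (L1) and Lemma \ref{covers}. Hence $\pi_kL_fX$ has $B^{p^j}$, with the cyclic permutation action, as a direct summand. On this summand $(\sigma-1)^{p^j-1}\ne0$, as one sees by applying it to an element with a single non-zero coordinate. Since $j$ is arbitrary, $L_fX$ is not nilpotent.
\end{proof}

\begin{example}\rm
Here is the space mentioned at the beginning of the paper. Let $S=S^3_{(2)}$ and let $\sigma$ be its self-equivalence induced by the fifth power map of the group $S^3$. It acts on all homotopy groups as multiplication by $5$. Let $T$ be the homotopy fiber of the rationalization $S\to K(\qq,3)$, with the induced self-equivalence. Then $\pi_2T=\zz/2^\infty$, $\pi_3T=0$ and $\pi_tT=\pi_tS$ for $t>3$. By James's theorem \cite{J57} the last groups are annihilated by $4$. So the fundamental group of $X=(T\cov{2})_\sigma$ acts trivially on all higher homotopy groups.

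The fiber of $X\to T_\sigma$ is $K(\zz/2^\infty,1)$. It is obtained from $B\zz/2$ by extensions and a filtered colimit, so it is killed by $B\zz/2$. By Miller's theorem \cite{M} finite dimensional complexes are $B\zz/2$-null. This applies to $S$, $K(\qq,3)$ and $S^1$, so $T$ and $T_\sigma$ are null. Therefore $P_{B\zz/2}X\simeq T_\sigma$. On $\pi_2T_\sigma=\zz/2^\infty$ the operator $\sigma-1$ is multiplication by $4$, which is not nilpotent.
\end{example}

\begin{cor}\label{finite}
Let $A$ be a connected finite complex. Then $P_A$ preserves nilpotent spaces if and only if $\tilde K_*(A;\zz/p)\ne0$ for every prime $p$ such that $\tilde H_*(A;\zz/p)\ne0$. Here $K$ is periodic complex $K$-theory.
\end{cor}
\begin{proof}
By Theorem \ref{main} it is enough to show that $A$ kills a mod $p$ Moore space if and only if $\tilde K_*(A;\zz/p)\ne0$. If this group is zero then every space which is local for mod $p$ $K$-theory is $A$-null. So every space killed by $A$ has trivial mod $p$ $K$-theory, which mod $p$ Moore spaces do not. If the group is not zero then $A\wedge M(\zz/p,2)$ is a finite $p$-torsion suspension of type $1$. By Bousfield's unstable form of the thick subcategory theorem \cite[\S9]{B94}, a finite $p$-torsion suspension kills some suspension of any finite $p$-torsion complex of the same type. Apply this to $M(\zz/p,2)$.
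\end{proof}

Let now $E$ be a spectrum and $L_E$ the localization of spaces with respect to $E_*$ \cite{B75}. On connected spaces it has the form $L_f$ for a map $f$ such that the $f$-equivalences are exactly the $E_*$-equivalences \cite[1.E]{DF}. The implication from (2) to (3) in the next theorem goes back to Bousfield \cite{B82}.

\begin{theorem}\label{homological}
For a spectrum $E$ the following conditions are equivalent:
\begin{enumerate}
\item $L_E$ takes nilpotent spaces to nilpotent spaces,
\item for each prime $p$ with $E\wedge M(\zz/p,2)\not\simeq *$, none of the spaces $K(\zz/p,m)$, $m\ge1$, is $E_*$-acyclic,
\item there is a set of primes $J$ such that the $E_*$-equivalences of connected spaces are the $H_*(-;R)$-equivalences, where $R=\zz_{(J)}$ or $R=\bigoplus_{p\in J}\zz/p$.
\end{enumerate}
\end{theorem}
\begin{proof}
Write $L_E=L_f$ and let $J$ be the set of primes with $E\wedge M(\zz/p,2)\not\simeq *$. A connected space is killed by $L_E$ if and only if it is $E_*$-acyclic. So $J$ is the set of primes $p$ for which no mod $p$ Moore space is killed. If $f$ is a mod $p$ homology equivalence then all $K(\zz/p,m)$ are local and none of them is killed. If it is not, then some $K(\zz/p,m)$ is killed by Lemma \ref{EM}(2). Condition (2) thus says that $f$ has no exceptional primes, and (1) implies (2) by Theorem \ref{negative}.

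Assume (2), and let $C$ be the cofiber of a map $g$ of connected spaces. A spectrum is zero if and only if its rationalization and all its reductions modulo primes are zero. The rationalization of $E\wedge C$ is zero if and only if $\pi_*E\otimes\qq=0$ or $\tilde H_*(C;\qq)=0$. Its reduction modulo $p$ is zero if $p\notin J$, and also if $\tilde H_*(C;\zz/p)=0$. On the other hand, by (2) every $E_*$-equivalence is a mod $p$ homology equivalence for all $p\in J$. Hence (3) holds, with $R=\zz_{(J)}$ if $\pi_*E\otimes\qq\ne0$ and with $R=\bigoplus_{p\in J}\zz/p$ otherwise.

That (3) implies (1) is classical. For a nilpotent $X$ the space $L_EX$ is the localization of $X$ at $J$, or the product of its $p$-completions for $p\in J$ \cite[\S4]{B75}. Localizations and $p$-completions are nilpotent and can be computed stage by stage from one principal refinement of the Postnikov tower of $X$ \cite[Ch.~V, VI]{BK}. In each degree this bounds the nilpotence class independently of $p$, so the product is nilpotent as well.
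\end{proof}

\begin{example}\rm
Complex $K$-theory and the Morava $K$-theory $K(n)$ at a prime $p$, $1\le n<\infty$, do not vanish on the mod $p$ Moore space. They vanish on $K(\zz/p,2)$ and on $K(\zz/p,n+1)$ respectively \cite{AH,RW}. So the corresponding localizations do not preserve nilpotent spaces. By Corollary \ref{finite} the same is true of the unstable $v_n$-periodizations of \cite{B94} for $n\ge1$, which are nullifications with respect to finite $p$-torsion complexes of type $n+1$.
\end{example}

\end{document}
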